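\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Bor}{Bor}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\bSigma}{\mathbf{\Sigma}}
\newcommand{\cat}{{}^\frown}
\newcommand{\rt}{\langle\rangle}
\newcommand{\fin}{\mathrm{fin}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainlemma}[thm]{Main Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{quest}{Question}

\title[Generic boxes and Borel liftings]{Generic boxes and Borel liftings of the measure algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

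\begin{document}

\begin{abstract}
We prove in ZFC that no lifting of the Lebesgue measure algebra takes all of its values in a single Borel class. This solves a problem of A.~H.~Stone. We then show that Todor\v{c}evi\'c's Open Coloring Axiom, and hence PFA, implies that there is no Borel lifting at all. Both theorems also hold for linear liftings, for liftings of the category algebra, and for arbitrary embeddings of the measure algebra or of $\Pow(\omega)/\fin$ into the Borel sets.
\end{abstract}

\maketitle

\section{Introduction}

Much of analysis takes place modulo null sets, and one would often like to pick an actual set from each equivalence class without disturbing the Boolean operations. Von Neumann \cite{vN} proved that the Axiom of Choice makes this possible for Lebesgue measure. The sets that he obtains are only known to be measurable. Yet every class contains a $G_\delta$ set, and the density theorem provides $F_{\sigma\delta}$ representatives that respect finite intersections. This paper asks how simple the representatives can be once complements have to be respected too. For background we refer to \cite{Burke} and \cite[\S535]{Fremlin}.

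\begin{definition}
Let $X$ be a Polish space, $\mathcal I$ a $\sigma$-ideal on $X$ and $\A=\Bor(X)/\mathcal I$. A \emph{Borel lifting} of $\A$ is a Boolean homomorphism $\rho\colon\A\to\Bor(X)$ with $\rho(a)\in a$ for all $a$. More generally, a \emph{Borel additive lifting} assigns to each $a\in\A$ a Borel function $\varphi_a\colon X\to[0,1]$ so that $\varphi_1=1$, $\varphi_{a\vee b}=\varphi_a+\varphi_b$ for disjoint $a,b$, and $\varphi_a$ agrees modulo $\mathcal I$ with the characteristic function of any member of $a$.
\end{definition}

Every Borel lifting gives an additive one, and so does every linear lifting of $L^\infty$ by Borel functions. We call $\A$ a \emph{measure algebra} when $\mathcal I$ is the null ideal of a non-zero atomless $\sigma$-finite Borel measure, and a \emph{category algebra} when $X$ is non-empty and perfect and $\mathcal I$ is the meager ideal.

Under CH these algebras have Borel liftings, by a theorem of von Neumann and M.~H.~Stone \cite{vNS}. The construction is a recursion of length $\omega_1$ that forms countable unions of earlier values at every step, so it gives no control over Borel classes. A.~H.~Stone asked whether there can be a lifting of Lebesgue measure whose values have bounded Borel class (see \cite[535Z]{Fremlin}). The problem was open even under CH. Our first result is that the answer is negative in ZFC.

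\begin{thm}\label{thm:stone}
Let $\A$ be a measure or category algebra and $1\leq\xi<\omega_1$. For every Borel additive lifting of $\A$ there is $a\in\A$ so that $\{x:\varphi_a(x)>\frac12\}$ is not $\bSigma^0_\xi$. In particular, no lifting of $\A$ has all of its values in $\bSigma^0_\xi$.
\end{thm}

Without CH, the existence of a Borel lifting is a delicate matter. Carlson, Frankiewicz and Zbierski \cite{CFZ} showed that there is one after adding $\omega_2$ Cohen reals to a model of CH. Shelah \cite{Shelah} used the oracle chain condition to build a model in which there is none. His method was extended to linear liftings by Burke and Shelah \cite{BS} and to projective liftings by Just \cite{Just}. The same method gave the first model in which all automorphisms of $\Pow(\omega)/\fin$ are trivial. That conclusion was later derived from forcing axioms, and a large rigidity theory grew out of it (see \cite{Velickovic,Farah,FGVV}). For Borel liftings the corresponding step has been missing: to our knowledge it was open whether even PFA rules them out. The closest result we know is that of Dow and Hart \cite{DH}, that under the Open Coloring Axiom the measure algebra does not embed into $\Pow(\omega)/\fin$.

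Recall that the \emph{Open Coloring Axiom} (OCA) says the following. If $Y$ is a separable metrizable space and $E\subseteq Y^2$ is an open graph, then either $E$ has an uncountable clique or $Y$ is a countable union of $E$-independent sets. It is a consequence of PFA \cite[Chapter 8]{Todorcevic}.

\begin{thm}\label{thm:oca}
(OCA) No measure or category algebra has a Borel additive lifting. In particular, Lebesgue measure has neither a Borel lifting nor a linear Borel lifting.
\end{thm}

In the case of measure, it is not even important that $\rho(a)$ represents $a$.

\begin{thm}\label{thm:embed}
Let $\A$ be the Lebesgue measure algebra or $\Pow(\omega)/\fin$, and let $X$ be a Polish space. The range of a Boolean embedding of $\A$ into $\Bor(X)$ is never contained in a single class $\bSigma^0_\xi$, $\xi<\omega_1$. Under OCA there is no such embedding.
\end{thm}

Our method has a parallel in Schilhan's work \cite{Schilhan} on maximal independent sets in hypergraphs. There, a choice problem is brought into a canonical form, given by continuous functions, at the Cohen generic points of a countable product. A closed subspace of such points is then built one coordinate at a time along a countable ordinal, with finite supports taking care of the limits (see \cite[Sections 3.3 and 4.3]{Schilhan}). We treat a lifting in a similar way, but the subspaces differ. Those in \cite{Schilhan} are compact and consist entirely of mutually generic points, and on such a set the Borel sets under consideration become clopen. We use \emph{boxes} instead, that is, products of infinite subsets of $\omega$. A box can be thin enough to make the lifting canonical at its generic points, while still supporting a prescribed Borel rank.

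Some ingredients are borrowed. Proposition~\ref{prop:rank} is a version of the rank arguments of Steel \cite{Steel} and Miller \cite{Miller}. The use of an almost disjoint family in Claim~\ref{claim:ad} is familiar from Whitley's proof of Phillips' theorem \cite{Whitley}. Prescribing a set on only some of the annuli around a point goes back to \cite{Shelah}, and gluing partial functions along a clique is a standard use of OCA (see \cite{Todorcevic,Farah}).

Here is the plan. Section~2 is about Baire category in boxes and does not mention liftings. Section~3 contains the canonization result, Main Lemma~\ref{lem:main}. In Section~4 we apply it to continuum many disjoint Cantor sets and arrange the outcomes into an open graph. Section~5 derives Theorems~\ref{thm:stone}, \ref{thm:oca} and \ref{thm:embed}, and Section~6 lists some questions.

\section{Labelings and boxes}

Throughout this section $\xi\geq1$ is a fixed countable ordinal.

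\begin{enumerate}[label=(\alph*)]
\item Fix a tree $T\subseteq\omega^{<\omega}$ and a map $\rk\colon T\to\omega_1$ with $\rk\rt=\xi+2$, as follows. Nodes of rank $0$ are terminal. Any other node $\sigma$ has all the \emph{children} $\sigma\cat k$, $k\in\omega$. If $\rk\sigma=\eta+1$, they all have rank $\eta$. If $\rk\sigma$ is a limit, their ranks are positive and increase strictly to $\rk\sigma$.
\item $L$ is the set of terminal nodes and $I=T\setminus L$. The \emph{family} of $\sigma\in I$ is $C(\sigma)=\{\sigma\}\cup\{\sigma\cat k:k\in\omega\}$. Every node lies in at most two families.
\item Each $f\in\omega^I$ defines a \emph{labeling} $v_f\colon T\to2$ by $v_f(\rt)=0$ and
$$v_f(\sigma\cat k)=1\ \leftrightarrow\ v_f(\sigma)=0\wedge f(\sigma)=k.$$
Thus exactly one member of each family has label $1$. Changing $f$ at nodes with label $1$ does not change $v_f$.
\item $\Theta\colon\omega^I\to2^L$ is the continuous map $\Theta(f)=v_f\restriction L$.
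\item A \emph{side} is an infinite subset of $\omega$ that contains $0$. A \emph{box} is a product $B=\prod_{\sigma\in I}S_\sigma$ of sides. It is a closed subspace of $\omega^I$, and hence Polish.
\item Given a box $B$ and a finite $p\subseteq T$, let $[p]=\{f\in B:\forall\sigma\in p\,(v_f(\sigma)=1)\}$. This set is clopen in $B$, and $[p]\cap[q]=[p\cup q]$.
\item A subset of $B$ is \emph{$\eta$-open} if it is a union of sets $[p]$ in which all members of $p$ have rank at most $\eta$.
\end{enumerate}

\subsection{Borel rank}

We first show that on every box the label of $\langle0\rangle$ is hard to recover from the labels of the terminal nodes, even modulo a meager set. Fix a box $B=\prod_\sigma S_\sigma$.

\begin{lemma}\label{lem:basic}
Let $p\subseteq T$ be finite.
\begin{enumerate}
\item $[p]\neq\emptyset$ if and only if $\rt\notin p$, $p$ has at most one member in each family, and $k\in S_\sigma$ whenever $\sigma\cat k\in p$.
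\item If $[p]\neq\emptyset$ and $p$ contains no child of $\rt$, then $f(\rt)\neq0$ for some $f\in[p]$.
\item Let $O$ be a union of sets of the form $[r]$. If $O$ meets every non-empty $[q]$, then $O$ is dense in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions in (1) are clearly necessary. Suppose that they hold. Put $f(\sigma)=k$ if $\sigma\cat k\in p$. If $p$ contains no child of $\sigma$, choose $f(\sigma)\in S_\sigma\setminus\{0\}$ so large that no member of $p$ extends $\sigma\cat f(\sigma)$. We check by induction on length that if $\tau$ is an initial segment of a member of $p$, then $v_f(\tau)=1$ exactly when $\tau\in p$. This is true for $\rt$. Let $\tau=\sigma\cat k$. If $\tau\in p$, then $\sigma\notin p$, so $v_f(\sigma)=0$, and $f(\sigma)=k$. If $\tau\notin p$, then $f(\sigma)\neq k$. Hence $f\in[p]$, which proves (1) and (2).

For (3), let $f_0\in B$ and let $J\subseteq I$ be finite. Let $q$ collect, for each $\sigma\in J$, the member of $C(\sigma)$ that has label $1$ under $v_{f_0}$. Then $f_0\in[q]$, so there are $[r]\subseteq O$ and $f\in[r]\cap[q]$. For $\sigma\in J$ the labelings $v_f$ and $v_{f_0}$ agree on $C(\sigma)$, so either $v_f(\sigma)=1$ or $f(\sigma)=f_0(\sigma)$. Therefore $f'=(f_0\restriction J)\cup(f\restriction(I\setminus J))$ has the same labeling as $f$. So $f'\in[r]\subseteq O$, and $f'$ agrees with $f_0$ on $J$.
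\end{proof}

\begin{lemma}\label{lem:complement}
If $O\subseteq B$ is $\zeta$-open, then there is a $(\zeta+1)$-open set $G$, disjoint from $O$, so that $O\cup G$ is dense in $B$.
\end{lemma}

\begin{proof}
Let $G$ be the union of all $(\zeta+1)$-open sets disjoint from $O$. By Lemma~\ref{lem:basic}(3) it is enough to show that $O\cup G$ meets a given non-empty $[q]$. Fix $f\in[q]$.

Call a node $\tau$ \emph{critical} if $\rk\tau\leq\zeta$ and $\tau$ lies in a common family $C(\theta)$ with some $\sigma\in q$ of rank greater than $\zeta+1$. In this situation $\rk\theta>\zeta+1$ and $\tau$ is a child of $\theta$, so $\rk\theta$ is a limit. By (a) and (b) there are only finitely many critical nodes, and none of them is terminal. A critical $\tau$ has $v_f(\tau)=0$, because $v_f(\sigma)=1$. So it has a child $\tau^*$ with $v_f(\tau^*)=1$. Let
$$p=\{\sigma\in q:\rk\sigma\leq\zeta+1\}\cup\{\tau^*:\tau\text{ is critical}\}.$$
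Then $[p]$ is $(\zeta+1)$-open and contains $f$. If $[p]\cap O=\emptyset$, then $f\in G$ and we are done.

Otherwise there is $r$, with all members of rank at most $\zeta$, so that $[r]\subseteq O$ and $[p\cup r]\neq\emptyset$. No $\tau\in r$ is critical, since $\tau$ and $\tau^*$ lie in the same family. Thus no member of $r$ shares a family with a member of $q\setminus p$. As $[q]$ and $[p\cup r]$ are non-empty, $q\cup r$ satisfies the conditions of Lemma~\ref{lem:basic}(1). Hence $[q]$ meets $[r]\subseteq O$.
\end{proof}

\begin{prop}\label{prop:rank}
There is no $\bSigma^0_\xi$ set $D\subseteq2^L$ so that, for comeager many $f\in B$,
$$\Theta(f)\in D\ \leftrightarrow\ v_f(\langle0\rangle)=1.$$
\end{prop}

\begin{proof}
We show by induction on $\eta\geq1$ that for every $\bSigma^0_\eta$ set $D\subseteq2^L$, the set $B\cap\Theta^{-1}(D)$ differs from an $\eta$-open set by a meager set. A terminal node $\lambda$ has a parent $\theta$ of rank $1$. The sets
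$$\{f\in B:v_f(\lambda)=1\}=[\{\lambda\}]\quad\text{and}\quad\{f\in B:v_f(\lambda)=0\}=\bigcup_{\sigma\in C(\theta)\setminus\{\lambda\}}[\{\sigma\}]$$
are therefore $1$-open. Since $1$-open sets are closed under finite intersections and arbitrary unions, the case $\eta=1$ follows. For $\eta>1$, $D$ is a countable union of complements of $\bSigma^0_\zeta$ sets with $\zeta<\eta$, and we apply the inductive hypothesis and Lemma~\ref{lem:complement}.

If $D$ were as in the proposition, the set $W=\{f\in B:f(\rt)=0\}$ would thus differ from a $\xi$-open set $O$ by a meager set. Since $W$ is clopen and non-empty, $O$ is non-empty. Take a non-empty $[p]\subseteq O$ in which all members of $p$ have rank at most $\xi$. The children of $\rt$ have rank $\xi+1$. So by Lemma~\ref{lem:basic}(2), $[p]\setminus W$ is a non-empty open subset of $O\setminus W$, which contradicts the Baire category theorem.
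\end{proof}

\subsection{Generic boxes}

We will choose the sides of a box one after another. A set that is meager at some stage may well be comeager in the final box, since that box can be nowhere dense in the earlier one. The next lemma says that finitely many extra points in each side prevent this. It plays the role of the finite support iteration in \cite[Section 4.3]{Schilhan}.

Let $\prec$ be a well-order of $I$. For $\sigma\in I$ and a sequence of sides $\bar S=\langle S_\tau:\tau\prec\sigma\rangle$, let $B(\bar S)$ be the box with side $S_\tau$ at each $\tau\prec\sigma$ and side $\omega$ elsewhere.

\begin{lemma}\label{lem:box}
Suppose that to every such sequence $\bar S$ we have assigned an infinite set $R(\bar S)\subseteq\omega$ and a meager subset $N(\bar S)$ of $B(\bar S)$. Then there is a box $B=\prod_\sigma S_\sigma$ so that for every $\sigma\in I$, writing $\bar S=\langle S_\tau:\tau\prec\sigma\rangle$,
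\begin{enumerate}
\item $S_\sigma$ is the union of $R(\bar S)$ and a finite set,
\item $N(\bar S)\cap B$ is meager in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Independently of $\prec$, list $I$ without repetitions as $\langle\sigma_n:n\in\omega\rangle$. For $w\in\omega^{<\omega}$ let $O_w=\{f\in\omega^I:\forall n<|w|\,(f(\sigma_n)=w(n))\}$. Say that $w$ \emph{fits} a box if $w(n)$ belongs to its side at $\sigma_n$ for all $n<|w|$, that is, if $O_w$ meets the box. Partition $\omega$ into infinite sets $\Omega_\sigma$, $\sigma\in I$.

We proceed by recursion along $\prec$. At stage $\sigma$ we are given $\bar S=\langle S_\tau:\tau\prec\sigma\rangle$. Cover $N(\bar S)$ by closed nowhere dense subsets $F^\sigma_m$ of $B(\bar S)$, $m\in\omega$. Let $\langle(m_e,w_e):e\in\Omega_\sigma\rangle$ list all pairs $(m,w)$ in which $w$ fits $B(\bar S)$. For each $e\in\Omega_\sigma$, first pad $w_e$ with zeros until it has length at least $e$. Then extend the result to some $w'_e$ that fits $B(\bar S)$ and satisfies $O_{w'_e}\cap F^\sigma_{m_e}=\emptyset$. Finally, if $\sigma=\sigma_n$, put
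$$S_\sigma=R(\bar S)\cup\{0\}\cup\Bigl\{w'_e(n):e\leq n<|w'_e|\text{ and }e\in\bigcup_{\tau\preceq\sigma}\Omega_\tau\Bigr\}.$$
This is a side, and (1) holds.

For (2), fix $\sigma$, $m$ and a sequence $w$ that fits $B$. Then $w$ fits $B(\bar S)$, so $(m,w)=(m_e,w_e)$ for some $e\in\Omega_\sigma$. We check that $w'_e$ fits $B$. Let $|w|\leq n<|w'_e|$. If $n<e$, then $w'_e(n)=0$. If $\sigma_n\prec\sigma$, then $w'_e(n)\in S_{\sigma_n}$ because $w'_e$ fits $B(\bar S)$. In the remaining case $e\leq n$ and $\sigma\preceq\sigma_n$, and $w'_e(n)$ was put into $S_{\sigma_n}$ at stage $\sigma_n$. So $O_{w'_e}\cap B$ is a non-empty open subset of $O_w\cap B$ that misses $F^\sigma_m$. Hence $F^\sigma_m\cap B$ is nowhere dense in $B$.
\end{proof}

\section{The Main Lemma}

It is convenient to look at a lifting one point at a time.

\begin{definition}
Let $X$ be a Polish space and $\A$ a Boolean algebra. A \emph{kernel on $X$ over $\A$} is a family $\langle\nu_x:x\in X\rangle$ of finitely additive probability measures on $\A$ so that $x\mapsto\nu_x(a)$ is Borel for every $a\in\A$. We write $H(a)=\{x\in X:\nu_x(a)>\frac12\}$.
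\end{definition}

No regularity is assumed in the variable $a$, and the measures $\nu_x$ need not respect any infinite joins. Nevertheless, at the Cohen generic points of a suitable box, a kernel evaluates a whole well-founded system of infinite joins correctly. We keep the notation of Section~2.

\begin{mainlemma}\label{lem:main}
Let $\nu$ be a kernel on $2^L$ over a $\sigma$-complete Boolean algebra $\A$. Suppose that there are $a_\lambda\in\A$, $\lambda\in L$, with $\nu_t(a_\lambda)=t(\lambda)$ for all $t\in2^L$. Then there are a box $B$ and elements $a_\sigma\in\A$, $\sigma\in I$, so that for comeager many $f\in B$,
\begin{equation}\tag{$*_0$}
\forall\sigma\in T\ \bigl(\nu_{\Theta(f)}(a_\sigma)=v_f(\sigma)\bigr).
\end{equation}
\end{mainlemma}

\begin{proof}
Let $\prec$ be a well-order of $I$ in which nodes of smaller rank come first. Given sides $S_\sigma$, we define recursively, for $k\in\omega$ and $S\subseteq\omega$,
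\begin{equation}\tag{$*_1$}
b_{\sigma,k}=a_{\sigma\cat k}-\bigvee_{j<k}a_{\sigma\cat j},\qquad b_\sigma(S)=\bigvee_{k\in S}b_{\sigma,k},\qquad a_\sigma=-b_\sigma(S_\sigma).
\end{equation}
For fixed $\sigma$, the elements $b_{\sigma,k}$ are pairwise disjoint and depend only on $\bar S=\langle S_\tau:\tau\prec\sigma\rangle$. Given $\bar S$ and $R\subseteq\omega$, let
$$N(\bar S,R)=\bigl\{f\in B(\bar S):\forall k\,\bigl(\nu_{\Theta(f)}(b_{\sigma,k})=0\bigr)\wedge\nu_{\Theta(f)}(b_\sigma(R))>0\bigr\}.$$

\begin{claim}\label{claim:ad}
For every $\bar S$ there is an infinite $R\subseteq\omega$ so that $N(\bar S,R)$ is meager in $B(\bar S)$.
\end{claim}

\begin{proof}
Let $\mathcal R$ be an uncountable almost disjoint family of infinite subsets of $\omega$, and suppose that no $R\in\mathcal R$ works. The sets
$$N_m(R)=\bigl\{f\in N(\bar S,R):\nu_{\Theta(f)}(b_\sigma(R))>\tfrac1m\bigr\}$$
are Borel. So for each $R\in\mathcal R$ there are $m\geq1$ and a non-empty basic open $W\subseteq B(\bar S)$ in which $N_m(R)$ is comeager. The same pair $(m,W)$ occurs for infinitely many $R$. Hence there are distinct $R_1,\dots,R_m\in\mathcal R$ and a point $f\in\bigcap_iN_m(R_i)$.

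For $i\neq j$, the element $b_\sigma(R_i)\wedge b_\sigma(R_j)=b_\sigma(R_i\cap R_j)$ is a join of finitely many $b_{\sigma,k}$, so it is $\nu_{\Theta(f)}$-null. It follows that $\sum_i\nu_{\Theta(f)}(b_\sigma(R_i))\leq1$. But each of the $m$ terms exceeds $\frac1m$.
\end{proof}

Choose $R(\bar S)$ by the claim and let $N(\bar S)=N(\bar S,R(\bar S))$. Lemma~\ref{lem:box} yields a box $B=\prod_\sigma S_\sigma$, and $(*_1)$ then defines the elements $a_\sigma$. Write $R_\sigma$ and $N_\sigma$ for the sets assigned to $\langle S_\tau:\tau\prec\sigma\rangle$. The set $B\setminus\bigcup_\sigma N_\sigma$ is comeager in $B$. Let $f$ belong to it and put $t=\Theta(f)$. We prove $(*_0)$ by induction on rank. For terminal nodes it is our assumption. Let $\sigma\in I$.

Suppose that $v_f(\sigma)=0$, and let $k=f(\sigma)$. Then $k\in S_\sigma$, and $\sigma\cat k$ is the only child of $\sigma$ with label $1$. By the inductive hypothesis $\nu_t(b_{\sigma,k})=1$. Since $b_{\sigma,k}\leq b_\sigma(S_\sigma)$, we get $\nu_t(a_\sigma)=0$.

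Suppose that $v_f(\sigma)=1$. Then all children of $\sigma$ have label $0$, so $\nu_t(b_{\sigma,k})=0$ for all $k$. As $f\notin N_\sigma$, also $\nu_t(b_\sigma(R_\sigma))=0$. Finally $S_\sigma\setminus R_\sigma$ is finite, so $\nu_t(b_\sigma(S_\sigma))=0$ and $\nu_t(a_\sigma)=1$.
\end{proof}

\begin{cor}\label{cor:hard}
Let $P$ be homeomorphic to $2^\omega$ and let $\nu$ be a kernel on $P$ over a $\sigma$-complete algebra $\A$. Suppose that the characteristic function of every clopen subset of $P$ has the form $u\mapsto\nu_u(a)$. Then for every $1\leq\xi<\omega_1$ there is $a\in\A$ so that no $\bSigma^0_\xi$ subset of $P$ contains $\{u:\nu_u(a)=1\}$ and is disjoint from $\{u:\nu_u(a)=0\}$.
\end{cor}

\begin{proof}
Take the tree $T$ for $\xi$, identify $P$ with $2^L$, and let $B$ and $a=a_{\langle0\rangle}$ be given by Main Lemma~\ref{lem:main}. If $D$ separates the two sets, then $\Theta(f)\in D\leftrightarrow v_f(\langle0\rangle)=1$ for every $f\in B$ satisfying $(*_0)$. By Proposition~\ref{prop:rank}, $D$ is not $\bSigma^0_\xi$.
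\end{proof}

\section{An open graph}

Corollary~\ref{cor:hard} produces a different element for each $\xi$. To rule out Borel liftings we want one element that works for uncountably many $\xi$. We will use a different Cantor set for each $\xi$ and prescribe the element only on part of a neighborhood of that set, leaving room for the others.

\subsection{Tree kernels}

Let $A=\omega\times2$ and $Q=A^{<\omega}$. We write the nodes of $Q$ as pairs $(d,w)$, where $d\in\omega^{<\omega}$ and $w\in2^{<\omega}$ have the same length, and we identify $A^\omega$ with $\omega^\omega\times2^\omega$. For $s\in Q$ let $Q_s=\{s'\in Q:s\subseteq s'\}$.

\begin{definition}
A \emph{tree kernel} is a kernel $\nu$ on $A^\omega$ over $\Pow(Q)$ so that $\nu_t(Q_s)=1$ whenever $s\subseteq t$.
\end{definition}

For $c\in\omega^\omega$ and $s=(d,w)\in Q$ define
$$\ell_c(s)=\max\{n\leq|s|:d\restriction n=c\restriction n\},\qquad\pi_c(s)=w\restriction\ell_c(s).$$
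One may think of $\{s:\ell_c(s)=n\}$ as the $n$'th annulus around the Cantor set $\{c\}\times2^\omega$. The map $\pi_c$ cuts this annulus into $2^n$ pieces. For $j<3$ and $y\subseteq2^{<\omega}$, let $g_{c,j,y}$ be the partial function from $Q$ to $2$ with domain $\{s:\ell_c(s)\not\equiv j\pmod3\}$ that is given by
$$g_{c,j,y}(s)=1\ \leftrightarrow\ \pi_c(s)\in y.$$

\begin{lemma}\label{lem:local}
Let $\nu$ be a tree kernel and $c\in\omega^\omega$. There are $j(c)<3$ and, for each $1\leq\xi<\omega_1$, a set $y(c,\xi)\subseteq2^{<\omega}$ with the following property. If the characteristic function of $a\subseteq Q$ extends $g_{c,j(c),y(c,\xi)}$, then $H(a)$ is not $\bSigma^0_\xi$.
\end{lemma}

\begin{proof}
For $u\in2^\omega$ and $y\subseteq2^{<\omega}$ put $\mu_u(y)=\nu_{(c,u)}(\pi_c^{-1}(y))$. This is a kernel on $2^\omega$ over $\Pow(2^{<\omega})$. If $r=u\restriction n$, then $\pi_c$ maps $Q_{(c\restriction n,r)}$ into the set of extensions of $r$, so that set has $\mu_u$-measure $1$. Consequently, for $K\subseteq2^n$, the set of all extensions of members of $K$ has $\mu_u$-measure $1$ if $u\restriction n\in K$ and measure $0$ otherwise. Thus $\mu$ satisfies the hypothesis of Corollary~\ref{cor:hard} on every Cantor set $P\subseteq2^\omega$.

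Let $F_j=\{r\in2^{<\omega}:|r|\equiv j\pmod3\}$. The three Borel sets $\{u:\mu_u(F_j)\leq\frac13\}$ cover $2^\omega$. So for some $j=j(c)$, the corresponding set contains a Cantor set $P$. Let $y=y(c,\xi)$ be given by Corollary~\ref{cor:hard} for $\xi$ and the restriction of $\mu$ to $P$.

If $a$ is as in the statement, then $a\mathbin\triangle\pi_c^{-1}(y)\subseteq\pi_c^{-1}(F_j)$. Hence
$$|\nu_{(c,u)}(a)-\mu_u(y)|\leq\tfrac13\quad\text{for all }u\in P.$$
So $\{u\in P:(c,u)\in H(a)\}$ contains $\{u\in P:\mu_u(y)=1\}$ and misses $\{u\in P:\mu_u(y)=0\}$. It is therefore not $\bSigma^0_\xi$, and neither is $H(a)$.
\end{proof}

\subsection{The graph}

Fix a tree kernel $\nu$, together with $j(c)$ and $y(c,\xi)$ as in Lemma~\ref{lem:local}, and abbreviate $g_{c,j(c),y(c,\xi)}$ to $g_{c,\xi}$. Let $Y=\omega^\omega\times(\omega_1\setminus\{0\})$. Choose pairwise distinct reals $z_\xi\in2^\omega$, $\xi<\omega_1$. We make $Y$ a separable metrizable space by identifying it with its image under the injection
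$$(c,\xi)\mapsto(c,\,z_\xi,\,j(c),\,y(c,\xi))\in\omega^\omega\times2^\omega\times3\times\Pow(2^{<\omega}).$$

\begin{definition}\label{def:graph}
Two points $(c,\xi)$ and $(c',\xi')$ of $Y$ are joined by an edge of $E$ if $\xi\neq\xi'$, $c\neq c'$ and, for the least $n$ with $c(n)\neq c'(n)$,
$$j(c)=j(c')\equiv n\pmod3\quad\text{and}\quad y(c,\xi)\cap2^{<n}=y(c',\xi')\cap2^{<n}.$$
\end{definition}

Every edge is witnessed by finitely much information about the two images, so $E$ is an open graph on $Y$.

\begin{lemma}\label{lem:compatible}
If $(c,\xi)\mathrel E(c',\xi')$, then $g_{c,\xi}$ and $g_{c',\xi'}$ agree on their common domain.
\end{lemma}

\begin{proof}
Let $n$ be as in Definition~\ref{def:graph} and let $s=(d,w)$ lie in both domains. Then neither $\ell_c(s)$ nor $\ell_{c'}(s)$ equals $n$. They cannot both exceed $n$, since that would give $c(n)=d(n)=c'(n)$. So one of them is smaller than $n$. As $c\restriction n=c'\restriction n$, they are then equal, and $\pi_c(s)=\pi_{c'}(s)\in2^{<n}$. The sets $y(c,\xi)$ and $y(c',\xi')$ agree on $2^{<n}$.
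\end{proof}

\begin{lemma}\label{lem:chromatic}
$Y$ is not a countable union of $E$-independent sets.
\end{lemma}

\begin{proof}
Let $Y=\bigcup_{k\in\omega}Y_k$, and fix $\xi$ for the moment. By the Baire category theorem there are $k\in\omega$, $j<3$ and $d\in\omega^{<\omega}$ so that
$$Z=\{c\in\omega^\omega:(c,\xi)\in Y_k\wedge j(c)=j\}$$
is dense in the set of extensions of $d$. Lengthening $d$, we may assume that $n=|d|\equiv j\pmod3$. For every $m\in\omega$ some member of $Z$ extends $d\cat m$, while $2^{<n}$ has only finitely many subsets. So there are $x\subseteq2^{<n}$ and $c^0_\xi,c^1_\xi\in Z$ extending $d$ with
$$c^0_\xi(n)\neq c^1_\xi(n)\quad\text{and}\quad y(c^0_\xi,\xi)\cap2^{<n}=y(c^1_\xi,\xi)\cap2^{<n}=x.$$

There are only countably many quadruples $(k,j,d,x)$, so the same one is obtained for two ordinals $\xi\neq\xi'$. Choose $i<2$ with $c^i_{\xi'}(n)\neq c^0_\xi(n)$. Then $(c^0_\xi,\xi)$ and $(c^i_{\xi'},\xi')$ lie in $Y_k$ and are joined by an edge.
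\end{proof}

\begin{prop}\label{prop:notree}
(OCA) There is no tree kernel.
\end{prop}

\begin{proof}
Suppose that there is one, and form $Y$ and $E$ as above. By Lemma~\ref{lem:chromatic} and OCA there is an uncountable clique $K\subseteq Y$. By Lemma~\ref{lem:compatible} there is $a\subseteq Q$ whose characteristic function extends $g_{c,\xi}$ for every $(c,\xi)\in K$. Distinct members of $K$ have distinct second coordinates, so these coordinates are unbounded in $\omega_1$. By Lemma~\ref{lem:local}, $H(a)$ belongs to no class $\bSigma^0_\xi$ with $\xi<\omega_1$. But $H(a)$ is Borel by the definition of a kernel.
\end{proof}

\section{Main results and applications}

It remains to extract a tree kernel from a lifting. Very little is needed for this.

\begin{definition}
A kernel $\nu$ on $X$ over $\A$ is \emph{wide} if there is a sequence $\langle a_n:n\in\omega\rangle$ in $\A$ so that uncountably many elements of $2^\omega$ have the form $\langle\nu_x(a_n):n\in\omega\rangle$ for some $x\in X$.
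\end{definition}

We use the following combination of Sikorski's extension criterion and extension theorem. Here $a^1=a$ and $a^0=-a$.

\begin{fact}[{see \cite[5.5 and 5.9]{Koppelberg}}]
Let $\langle b_i:i\in J\rangle$ be a family in a Boolean algebra $\mathfrak B$ and $\langle e_i:i\in J\rangle$ a family in a complete Boolean algebra $\A$. Suppose that $\bigwedge_ib_i^{\varepsilon(i)}=0$ implies $\bigwedge_ie_i^{\varepsilon(i)}=0$ for every finite partial function $\varepsilon$ from $J$ to $2$. Then some homomorphism from $\mathfrak B$ to $\A$ maps each $b_i$ to $e_i$.
\end{fact}

\begin{lemma}\label{lem:normal}
Let $\nu$ be a wide kernel on $X$ over a complete Boolean algebra $\A$. Then there are a continuous $h\colon A^\omega\to X$ and a homomorphism $\Phi\colon\Pow(Q)\to\A$ so that $\langle\nu_{h(t)}\circ\Phi:t\in A^\omega\rangle$ is a tree kernel.
\end{lemma}

\begin{proof}
Let $\langle a_n:n\in\omega\rangle$ witness that $\nu$ is wide. The set
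$$\{(z,x)\in2^\omega\times X:\forall n\,(\nu_x(a_n)=z(n))\}$$
is Borel. Its projection to $2^\omega$ is analytic and uncountable, so it contains a Cantor set $D$. The Jankov--von Neumann theorem gives a Baire measurable $h_0\colon D\to X$ with $\nu_{h_0(z)}(a_n)=z(n)$ for all $z\in D$ and all $n$. It is continuous on a dense $G_\delta$ subset of $D$. After passing to a smaller Cantor set, we may assume that $h_0$ is continuous. (For these facts see \cite[29.1, 18.1 and 8.38]{Kechris}.)

Since $D$ is perfect, we can choose sequences $\iota(s)\in2^{<\omega}$, $s\in Q$, each an initial segment of a member of $D$, as follows: $\iota(\rt)=\rt$, and the sequences $\iota(s\cat i)$, $i\in A$, are pairwise incompatible proper extensions of $\iota(s)$. Put
$$h(t)=h_0\Bigl(\bigcup_n\iota(t\restriction n)\Bigr),\qquad e_s=\bigwedge_{n<|\iota(s)|}a_n^{\iota(s)(n)}.$$
Then $h$ is continuous and $\nu_{h(t)}(e_s)=1$ whenever $s\subseteq t$. Moreover $e_{\rt}=1$, $e_s\leq e_{s'}$ for $s'\subseteq s$, and $e_s\wedge e_{s'}=0$ for incompatible $s,s'$.

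We need a homomorphism $\Phi$ with $\Phi(Q_s)=e_s$, and we check the hypothesis of the Fact. Let $J_0,J_1\subseteq Q$ be finite with $\bigcap_{s\in J_1}Q_s\subseteq\bigcup_{s\in J_0}Q_s$. We may assume that $\rt\in J_1$. If $J_1$ has two incompatible members, then $\bigwedge_{s\in J_1}e_s=0$. Otherwise the longest member $s^*$ of $J_1$ lies in $\bigcap_{s\in J_1}Q_s$. It therefore extends some $s'\in J_0$, and $e_{s^*}\leq e_{s'}$. In both cases $\bigwedge_{s\in J_1}e_s\leq\bigvee_{s\in J_0}e_s$, as required.
\end{proof}

\begin{thm}\label{thm:general}
Suppose that $\nu$ is a wide kernel on a Polish space over a complete Boolean algebra $\A$. Then
\begin{enumerate}
\item for every $1\leq\xi<\omega_1$ there is $a\in\A$ so that $H(a)$ is not $\bSigma^0_\xi$,
\item OCA fails.
\end{enumerate}
\end{thm}

\begin{proof}
Take $h$ and $\Phi$ from Lemma~\ref{lem:normal}. Then (2) follows from Proposition~\ref{prop:notree}. For (1), apply Lemma~\ref{lem:local} to the tree kernel and any $c\in\omega^\omega$. We get $a\subseteq Q$ so that
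$$\{t:\nu_{h(t)}(\Phi(a))>\tfrac12\}=h^{-1}(H(\Phi(a)))$$
is not $\bSigma^0_\xi$. Since $h$ is continuous, $H(\Phi(a))$ is not $\bSigma^0_\xi$ either.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:stone} and \ref{thm:oca}]
Let $\A=\Bor(X)/\mathcal I$ be a measure or category algebra. It is ccc and $\sigma$-complete, hence complete. A Borel additive lifting defines a kernel by $\nu_x(a)=\varphi_a(x)$. Let $\langle U_n:n\in\omega\rangle$ be a base for $X$ and let $a_n$ be the class of $U_n$. For all $x$ outside a single set in $\mathcal I$, the sequence $\langle\nu_x(a_n):n\in\omega\rangle$ is the characteristic function of $\{n:x\in U_n\}$. There are uncountably many such $x$, and they give distinct sequences. So $\nu$ is wide and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Let $e\colon\A\to\Bor(X)$ be an embedding. We write $[B]$ for the class of a set $B$ in $\A$. In each of the two cases we find a wide kernel over a complete algebra whose sets $H(a)$ are exactly the values of $e$. Theorem~\ref{thm:general} then finishes the proof.

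For the Lebesgue measure algebra we use the usual measure on $2^\omega$. Let $\nu_x(a)=1$ if $x\in e(a)$ and $\nu_x(a)=0$ otherwise. Let $a_n=[\{z:z(n)=1\}]$ and $\psi(x)=\langle\nu_x(a_n):n\in\omega\rangle$. Then $e([C])=\psi^{-1}(C)$ for every clopen $C\subseteq2^\omega$. Suppose that the range of $\psi$ is countable. Take a closed set $K$ of positive measure that misses it, a point $x\in e([K])$, and a clopen set $C\ni\psi(x)$ disjoint from $K$. Then $x\in e([K])\cap e([C])=\emptyset$, which is absurd. So $\nu$ is wide.

In the other case identify $\A$ with $\Pow(2^{<\omega})/\fin$. Define a kernel over $\Pow(2^{<\omega})$ by letting $\nu_x(a)=1$ if $x\in e([a])$ and $\nu_x(a)=0$ otherwise. For $r\in2^{<\omega}$ let $a_r$ be the set of extensions of $r$. For $z\in2^\omega$ pick $x_z\in e([\{z\restriction n:n\in\omega\}])$. The set $\{z\restriction n:n\in\omega\}$ is almost contained in $a_r$ if $r\subseteq z$, and is disjoint from $a_r$ otherwise. So $\nu_{x_z}(a_r)=1$ exactly when $r\subseteq z$, and the countably many sets $a_r$ witness that $\nu$ is wide.
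\end{proof}

\section{Concluding remarks}

OCA was used only once, to find a clique in the graph of Section~4. A clique does more than we need, since it would be enough to have a single set that extends $g_{c,\xi}$, for some $c$ depending on $\xi$, for unboundedly many $\xi$. By \cite{CFZ}, the failure of CH does not suffice to produce such a set. We have not been able to obtain one from Martin's Axiom.

\begin{quest}
Is $\mathrm{MA}+2^{\aleph_0}=\aleph_2$ consistent with the existence of a Borel lifting of Lebesgue measure?
\end{quest}

In the Sacks and splitting models, the method of \cite{Schilhan} assembles many maximal objects from $\omega_1$ compact pieces. One could try to assemble a lifting in this way. By Theorem~\ref{thm:stone}, the Borel classes of its values would have to grow along the construction.

\begin{quest}
Does Lebesgue measure have a Borel lifting after the $\omega_2$-length countable support iteration of Sacks or splitting forcing over a model of CH?
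\end{quest}

Finally, the contradiction in Proposition~\ref{prop:notree} rests on the Borel hierarchy having length $\omega_1$. It says nothing about larger pointclasses, and so it does not recover the result of \cite{Just}.

\begin{quest}
Does PFA imply that Lebesgue measure has no lifting by projective sets?
\end{quest}

\end{document}
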